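\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pa}{\partial}
\newcommand{\Ot}{\widetilde O}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[2]{\smallskip\noindent\textbf{step #1} #2.}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Blow up at the boundary for critical NLS]{Blow up at the boundary for the mass critical NLS\\ with Dirichlet condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\R^2$ be a smooth bounded domain. We study the focusing cubic Schr\"odinger equation
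$$i\pa_tu+\Delta u+|u|^2u=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\pa\Omega.$$
The known constructions of blow up solutions produce singularities at interior points. We prove that a singularity can also form on the boundary, and at any prescribed point $x_0\in\pa\Omega$: there is an $H^1_0$ solution such that
$$|u(t)|^2\rightharpoonup 2\|Q\|_{L^2}^2\delta_{x_0},\qquad \|\nabla u(t)\|_{L^2}\sim\left|\frac{\log|t|}{t}\right|\quad\text{as }t\uparrow0,$$
where $Q$ is the ground state. The solution consists of two bubbles. Their mutual interaction makes them shrink fast enough to escape the repulsion of the boundary. No symmetry or convexity of $\Omega$ is assumed. The same proof shows that every smooth bounded domain carries a global solution whose $H^1$ norm tends to infinity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General setting}
Let $\Omega$ be a bounded domain of $\R^2$ with smooth boundary. This paper deals with the mass critical problem
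\begin{equation}\label{nls}
i\pa_tu+\Delta u+|u|^2u=0\ \text{ in }\Omega,\qquad u|_{\pa\Omega}=0.
\end{equation}
We use the following facts on the Cauchy problem; see \cite{Vl,OO} and \cite[Section 3.6]{Ca}. Each $u_0\in H^1_0(\Omega)$ gives rise to a maximal solution $u\in C(I,H^1_0(\Omega))$. This solution depends continuously on $u_0$, conserves mass and energy, and $\|\nabla u(t)\|_{L^2}\to\infty$ at any finite endpoint of $I$. Uniqueness holds among all weak solutions in $L^\infty_{\rm loc}(I,H^1_0(\Omega))$. If in addition $u_0\in H^2(\Omega)$, then $u\in C(I,H^2)\cap C^1(I,L^2)$, by the estimate of Brezis and Gallou\"et \cite{BG}.

Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$ on $\R^2$. By the sharp Gagliardo--Nirenberg inequality \cite{We83}, solutions of \eqref{nls} with $\|u_0\|_{L^2}<\|Q\|_{L^2}$ are global and bounded in $H^1$. If $v(t)$ solves the cubic equation on an open set $D_t$ for large $t>0$, then its pseudo-conformal transform
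\begin{equation}\label{pc}
u(\tau,x)=t\,e^{-it|x|^2/4}\,v(t,tx),\qquad t=-1/\tau,
\end{equation}
solves the same equation on $t^{-1}D_t$, and conversely. On $\R^2$, the choice $v=e^{it}Q$ gives a solution of mass $\|Q\|_{L^2}^2$ which blows up at the pseudo-conformal rate $|\tau|^{-1}$.

\subsection{Blow up at interior points}
Kavian \cite{Ka} obtained blow up in star-shaped domains by a virial argument, which does not locate the singularity. Burq, G\'erard and Tzvetkov \cite{BGT} showed that the explicit solution above can be cut off and corrected into a solution of \eqref{nls} that blows up at any given point of $\Omega$. Godet \cite{Go} treated several points. Planchon and Rapha\"el \cite{PR} proved the existence and stability of the log--log regime in a domain. In these three works the bubble stays at a positive distance from $\pa\Omega$, so that the boundary is a small perturbation.

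\subsection{The problem of boundary blow up}
It is natural to ask whether a solution of \eqref{nls} can concentrate at a point of $\pa\Omega$. The available evidence points the other way, because a Dirichlet boundary repels solitary waves; see \cite{FM} for a formal and numerical study of the problem in bounded domains. Banica \cite{Ba} studied the question at the mass $\|Q\|_{L^2}^2$. She proved that boundary blow up would have to be strictly faster than the pseudo-conformal rate, and she excluded it under geometric conditions, for instance in a half-plane. To our knowledge, no example of boundary blow up has been given for \eqref{nls}, for any mass and in any smooth domain.

\subsection{Main results}
We show that such examples exist in every smooth bounded domain and at every boundary point.

\begin{theorem}[Blow up at the boundary]\label{th1}
Let $x_0\in\pa\Omega$. Let $\mathbf n$ be the inner unit normal and $\mathbf e$ a unit tangent vector at $x_0$. There exist $t_1>0$ and a solution $u\in C([-t_1,0),H^1_0(\Omega))$ of \eqref{nls} of the form
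\begin{equation}\label{dec1}
u(t,x)=e^{i\gamma(t)}\sum_{k=1}^2\frac1{\lam(t)}Q\Big(\frac{x-x_k(t)}{\lam(t)}\Big)+r(t,x),
\end{equation}
where, as $t\uparrow0$, $\|r(t)\|_{L^2(\Omega)}+|t|\,\|\nabla r(t)\|_{L^2(\Omega)}\to0$ and
$$\lam(t)=(1+o(1))\left|\frac{t}{\log|t|}\right|,\qquad x_{1,2}(t)=x_0+|t|\big(20\,\mathbf n\pm\mathbf e+o(1)\big).$$
In particular,
\begin{equation}\label{rate}
|u(t)|^2\rightharpoonup2\|Q\|_{L^2}^2\delta_{x_0},\qquad
\|\nabla u(t)\|_{L^2}=\sqrt2\,\|\nabla Q\|_{L^2}(1+o(1))\left|\frac{\log|t|}t\right|.
\end{equation}
Moreover, the $H^1$ norm of $u(t)$ on $\Omega\cap\{|x-x_0|>35|t|\}$ tends to $0$.
\end{theorem}

\begin{theorem}[Infinite time blow up in any domain]\label{th2}
Let $x_0\in\Omega$, let $\mathbf e$ be a unit vector, and let $0<r_0<\frac1{15}\operatorname{dist}(x_0,\pa\Omega)$. There exists a solution $u\in C([0,\infty),H^1_0(\Omega))$ of \eqref{nls} such that, as $t\to+\infty$,
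$$\Big\|u(t)-e^{i\gamma(t)}\sum_{k=1}^2\frac1{\lam(t)}Q\Big(\frac{\cdot-x_k(t)}{\lam(t)}\Big)\Big\|_{H^1(\Omega)}\to0,\qquad\lam(t)=\frac{r_0+o(1)}{\log t},$$
with $x_{1,2}(t)\to x_0\pm r_0\mathbf e$. In particular, $\|\nabla u(t)\|_{L^2}$ grows like $\log t$.
\end{theorem}

\noindent\emph{Comments on the main results.}

\smallskip
\noindent\emph{1. The mechanism.} Here is a heuristic explanation. A bubble moving toward a flat wall can only be slowed down by it. To reach the wall at time $0$, it must therefore be at distance $O(|t|)$. Its width has to be much smaller than this distance, which rules out both the log--log and the pseudo-conformal regimes. Martel and Rapha\"el \cite{MR} discovered that, on $\R^2$, the attraction between bubbles with equal phases reduces the width to $|t/\log|t||$. At distance $c|t|$, the tail of such a bubble has relative size about $|t|^c$. If a pair of these bubbles is thrown at the wall fast enough, each one feels its partner much more than the boundary.

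The logarithmic regime is due to \cite{MR}, and we also take from that paper the profile $Q+a\rho$ and the general plan of the proof. This plan builds on the backwards compactness method of \cite{Me,RS}, the profiles of \cite{MRS} and the shooting argument of \cite{CMM}. Other strongly interacting regimes are constructed in \cite{Ng,LY,Zh}.

\smallskip
\noindent\emph{2. Loss of symmetry.} In \cite{MR}, an exact rotation symmetry forces the bubbles to have the same phase, scale and mass. A general domain destroys this symmetry. We find that the differences of the parameters obey a fourth order system, with one oscillatory pair of modes and one hyperbolic pair. The hyperbolic modes grow faster than any power of time, while the error caused by the boundary is only polynomially small. Theorem~\ref{th1} is therefore not obtained by a perturbation argument around the solution of \cite{MR}. We modulate the two bubbles independently and control these modes directly.

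\smallskip
\noindent\emph{3. The curved boundary.} The transform \eqref{pc} turns $\Omega$ into the expanding domain $t\Omega$, where the energy is not conserved. We cancel the boundary flux with a Rellich multiplier. This allows the square of the remainder to grow almost like $t^{-2}$ backwards in time, which is borderline for a remainder of size $t^{-1}$ as in \cite{MR}. We gain a power of $t$ by including the interaction as a linear term in the energy functional, in the manner of a normal form.

\smallskip
\noindent\emph{4. Unbounded orbits.} On the flat torus, X.~Chen \cite{Ch} recently constructed a critical mass solution of the focusing cubic equation which concentrates logarithmically in infinite time. Theorem~\ref{th2} gives unbounded global orbits for the Dirichlet problem, with no condition on the geometry.

\smallskip
\noindent\emph{5. Remaining questions.} Our solutions have mass $2\|Q\|_{L^2}^2$. We do not determine the least mass needed for boundary blow up. We make no claim of uniqueness, of stability, or of regularity beyond $H^1$.

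\subsection{Notation}
We write $\la u,v\ra=\re\int u\bar v$, $f(u)=|u|^2u$, $F(u)=\frac14|u|^4$ and $\Lambda=1+y\cdot\nabla$. Functions in $H^1_0$ are extended by zero. For large $t$, we set $\ell=\log t$. The notation $\Ot(t^{-\alpha})$ stands for a quantity bounded by $Ct^{-\alpha}\ell^C$ for some $C$. We write $A\asymp B$ when $A\lesssim B\lesssim A$.

Let $L_+=-\Delta+1-3Q^2$, $L_-=-\Delta+1-Q^2$ and $\mathcal L\eta=L_+\re\eta+iL_-\im\eta$. Let $\rho$ be the radial $H^1$ solution of $L_+\rho=\frac14|y|^2Q$. We recall some classical facts; see \cite{We85} and \cite[Section 1.5]{MR}. Every derivative of $Q$ or $\rho$ is bounded by $C(1+|y|)^Ce^{-|y|}$, and
\begin{equation}\label{asQ}
Q(r)\asymp(1+r)^{-\frac12}e^{-r},\qquad|Q'(r)+Q(r)|\lesssim(1+r)^{-1}Q(r).
\end{equation}
We have
\begin{equation}\label{ker}
L_-Q=0,\quad L_+\nabla Q=0,\quad L_+\Lambda Q=-2Q,\quad L_-(yQ)=-2\nabla Q,\quad L_-(|y|^2Q)=-4\Lambda Q.
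\end{equation}
Hence $\la\rho,Q\ra=\frac18\|yQ\|_{L^2}^2$, and we set $\kappa=(4\la\rho,Q\ra)^{-1}>0$. Define
$$V=(V^1,\dots,V^6)=\Big(-i\Lambda Q,\ -i\nabla Q,\ -Q,\ -yQ,\ \tfrac14|y|^2Q,\ i\rho\Big).$$
The entries $V^2$ and $V^4$ are vector valued, so $V$ has eight scalar components. In conditions involving $V^j$, the index runs over all eight. By \eqref{ker}, $\mathcal L(iV^j)$ belongs to the real span of these components. The matrix $\mathcal A=(\la V^l,iV^j\ra)$ is invertible, because $\la\Lambda Q,Q\ra=0$ while $\la\rho,Q\ra$, $\la\Lambda Q,|y|^2Q\ra$ and $\la\pa_1Q,y_1Q\ra$ are nonzero. Finally, there are $c,C>0$ such that
\begin{equation}\label{coer}
\la\mathcal L\eta,\eta\ra\ge c\|\eta\|_{H^1}^2-C\sum_j\la\eta,V^j\ra^2\qquad\text{for all }\eta\in H^1(\R^2).
\end{equation}

\subsection{Outline of the paper}
Sect.~\ref{s2} introduces a two-bubble approximate solution without symmetry and computes the forces acting on its parameters. In Sect.~\ref{s3} we solve the equation backwards from a large time $T$ and prove bounds which are uniform in $T$, for a suitable choice of two final parameters. In Sect.~\ref{s4} we let $T\to\infty$ and prove both theorems.

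\section{Approximate solution}\label{s2}

Let $(\mathbf e_1,\mathbf e_2)$ be the canonical basis. Set
$$x_*=20\,\mathbf e_2,\qquad\xi^\infty_{1,2}=x_*\pm\mathbf e_1,\qquad B=\{|x-x_*|<15\}.$$
We study, for large $t$,
\begin{equation}\label{eqv}
i\pa_tv+\Delta v+f(v)=0\ \text{ in }D_t,\qquad v|_{\pa D_t}=0,
\end{equation}
in the following two cases.
\begin{itemize}
\item[(E)] $D_t=t\Omega$, where $0\in\pa\Omega$ and the inner normal at $0$ is $\mathbf e_2$.
\item[(F)] $D_t=\Omega$, where $\overline B\subset\Omega$.
\end{itemize}
In both cases $\overline B\subset D_t$ for large $t$. In case (E), the map \eqref{pc} identifies \eqref{eqv} with \eqref{nls}. Thus the local theory and the conservation of mass are available for \eqref{eqv}. We fix $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$ and $\chi=1$ for $|x-x_*|\le13$.

\subsection{Two bubbles and their interaction}
For $z\in\R^2$ with $d=|z|\ge1$, let $Q_z=Q(\cdot+z)$ and
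$$g(d)=d^{-\frac12}e^{-d},\qquad G(d)=\int Q^3Q_z,\qquad h(d)=\int QQ_z.$$

\begin{lemma}[Interaction integrals]\label{l:int}
We have $G\asymp g$, $G'=-G+O(g/d)$ and $h=\frac12dG+O(g)$.
\end{lemma}

\begin{proof}
By \eqref{asQ}, $QQ_z\lesssim g(d)$ pointwise. Thus $\int(1+|y|)Q^3Q_z\lesssim g$. Integrating over $|y|\le1$ gives $G\gtrsim g$. By \eqref{asQ} again, $|\frac zd\cdot\nabla Q_z+Q_z|\lesssim d^{-1}(1+|y|)Q_z$, which gives the estimate on $G'$. Finally,
$$-2h=\la L_+\Lambda Q,Q_z\ra=\la\Lambda Q,Q_z^3-3Q^2Q_z\ra=-\int|y|QQ_z^3+O(g)=-dG+O(g),$$
where we used $\big||y|-d\big|\le|y+z|$.
\end{proof}

We set
\begin{equation}\label{zeta}
\zeta(d)=8d^{-3}\big(2\kappa G(d)\big)^{-\frac12},\qquad\text{so that}\qquad\frac{d\zeta}{dd}=\frac\zeta2\big(1+O(d^{-1})\big).
\end{equation}

Each bubble has its own parameters $p_k=(\lam_k,\xi_k,\gamma_k,\beta_k,b_k,a_k)$, with $\lam_k>0$ and $\xi_k,\beta_k\in\R^2$. We write $p=(p_1,p_2)$. Define unitary operators on $L^2(\R^2)$ by
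$$(T_k\eta)(x)=\frac1{\lam_k}e^{i(\gamma_k+\beta_k\cdot y_k-\frac14b_k|y_k|^2)}\eta(y_k),\qquad y_k=\frac{x-\xi_k}{\lam_k}.$$
The approximate solution is
$$P=P(p)=\chi\,(P_1+P_2),\qquad P_k=T_k(Q+a_k\rho).$$
We use the mean parameters
$$\lam=\sqrt{\lam_1\lam_2},\quad z=\frac{\xi_1-\xi_2}\lam,\quad d=|z|,\quad b=\frac{b_1+b_2}2,\quad a=\frac{a_1+a_2}2,$$
and the following quantities, which vanish for a configuration symmetric about its center:
$$\theta=\gamma_1-\gamma_2,\quad\mu=\log\frac{\lam_1}{\lam_2},\quad\hat b=b_1-b_2,\quad\hat a=a_1-a_2,\quad\hat\beta=\beta_1+\beta_2.$$
We say that $p$ is \emph{admissible at time $t$} if $d\ge1$ and
\begin{equation}\label{adm}
\begin{gathered}
|\zeta(d)-t|\le\tfrac12t,\quad|\xi_k-\xi_k^\infty|\le\ell^{-1},\quad|b_k|+|\beta_k|\le4t^{-1}\ell^{-3},\quad|a_k|\le2t^{-2},\\
|\theta|\le t^{-\frac34},\quad|\mu|\le t^{-\frac54},\quad|\hat b|+|\hat\beta|\le2t^{-\frac32}.
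\end{gathered}
\end{equation}
For large $t$, this implies
\begin{equation}\label{sizes}
d=2\ell+O(\log\ell),\qquad g\asymp G\asymp t^{-2}\ell^{-6},\qquad\lam=\frac{2+O(\ell^{-1})}d=\frac{1+o(1)}\ell.
\end{equation}
Here and below, $g$, $G$, $h$ and $\zeta$ are evaluated at $d$. Powers of $d$ and $\lam_k^{-1}$ are absorbed by the notation $\Ot$.

Let $R_k=T_kQ$ and $I=f(R_1+R_2)-f(R_1)-f(R_2)$. Since $\mathcal A$ is invertible, there are unique vectors $c_k=(c_k^1,\dots,c_k^6)\in\R^8$ such that
\begin{equation}\label{defc}
\la\lam_k^2T_k^{-1}I+c_k\cdot V,\,iV^j\ra=0\quad\text{for all }j.
\end{equation}
These are the forces acting on the parameters. The rest of the interaction is
$$\Phi=\Phi(p)=I+\sum_k\lam_k^{-2}T_k(c_k\cdot V).$$
Along a $C^1$ path $p(t)$, with $'=d/dt$, define $m_k=(m_k^1,\dots,m_k^6)$ by
\begin{equation}\label{defm}
\begin{aligned}
m_k^1&=\lam_k\lam_k'+b_k,&m_k^2&=\lam_k\xi_k'-2\beta_k,\\
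m_k^3&=\lam_k^2\gamma_k'-1-\lam_k\beta_k\cdot\xi_k'+|\beta_k|^2,\quad&m_k^4&=\lam_k^2\beta_k'-\lam_k\lam_k'\beta_k+\tfrac12b_km_k^2,\\
m_k^5&=\lam_k^2b_k'-b_k^2-2b_k\lam_k\lam_k'-a_k,&m_k^6&=\lam_k^2a_k'.
\end{aligned}
\end{equation}
Superscripts on $m_k$ and $c_k$ are always indices. We write $|m|=|m_1|+|m_2|$.

\begin{lemma}[Error and forces]\label{l:app}
Let $p(t)$ be admissible, with $t$ large.

\emph{(i)} The error $\Psi=i\pa_tP+\Delta P+f(P)$ is supported in $B$, and
\begin{equation}\label{Psi}
\Big\|\Psi-\chi\Phi-\chi\sum_k\lam_k^{-2}T_k\big((m_k-c_k)\cdot V\big)\Big\|_{H^1}=\Ot\big(t^{-4}\big)+\Ot\big(t^{-2}\big)|m|.
\end{equation}

\emph{(ii)} We have $|c_k|\lesssim g$ and $\|\Phi\|_{H^1}+\|\pa_p\Phi\|_{L^2}=\Ot(t^{-2})$. Moreover,
\begin{equation}\label{massP}
\|P\|_{L^2}^2=2\|Q\|_{L^2}^2+\kappa^{-1}a+2h+\Ot(t^{-\frac{11}4}).
\end{equation}

\emph{(iii)} The forces satisfy
\begin{gather}
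|c_1^1-c_2^1|+|c_1^4+c_2^4|+|c_1^6|+|c_2^6|=\Ot(t^{-\frac{11}4}),\qquad c_1^5-c_2^5=\Ot(t^{-\frac{13}4}),\label{cdiff}\\
c_1^6-c_2^6=8\kappa G\theta+\Ot(t^{-\frac72}).\label{flux}
\end{gather}
\end{lemma}

\begin{proof}
\step1{Equation of one bubble} A direct computation gives, for any $\eta(t,y)$,
\begin{equation}\label{conj}
\lam_k^2T_k^{-1}(i\pa_t+\Delta)T_k\eta=i\lam_k^2\pa_t\eta+\Delta\eta-\eta+\tfrac14a_k|y|^2\eta+m_k\cdot\mathrm M\eta,
\end{equation}
where $\mathrm M\eta=(-i\Lambda\eta,-i\nabla\eta,-\eta,-y\eta,\frac14|y|^2\eta,0)$. Take $\eta=Q+a_k\rho$ and use the equations of $Q$ and $\rho$. We get
\begin{equation}\label{one}
i\pa_tP_k+\Delta P_k+f(P_k)=\lam_k^{-2}T_k\Big[m_k\cdot V+a_k\,m_k\cdot\mathrm M\rho+a_k^2\big(3Q\rho^2+a_k\rho^3+\tfrac14|y|^2\rho\big)\Big].
\end{equation}

\step2{Overlap and cut-off} We have $|y_1|+|y_2|\ge de^{-|\mu|/2}\ge d-1$, and each of $|y_1|$, $|y_2|$ is at most twice the other plus $2d$. Hence $Q(y_1)Q(y_2)\lesssim g$ and, for every $N$,
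\begin{equation}\label{overlap}
\big\|(1+|y_1|+|y_2|)^Ne^{-|y_1|-|y_2|}\big\|_{L^1\cap L^\infty}=\Ot(t^{-2}).
\end{equation}
Where $\chi\ne1$, we have $|x-\xi_k|\ge11$. Thus, for every $N$,
\begin{equation}\label{tail}
\big\|(1+|y_k|)^Ne^{-|y_k|}\big\|_{L^1\cap L^\infty(\{\chi\ne1\})}\lesssim t^{-9}.
\end{equation}
Each monomial of $I$ contains a factor from each bubble. Therefore $|\lam_k^2T_k^{-1}I|\lesssim g$, which gives $|c_k|\lesssim g$. By \eqref{overlap}, $I$ and its derivatives of order at most two in $x$ and $p$ are $\Ot(t^{-2})$ in $L^2$. The bounds on $\Phi$ follow.

Replacing $R_k$ by $P_k$ in $I$ makes an error $\Ot(t^{-4})$ in $H^1$. With \eqref{one} and \eqref{tail}, this proves \eqref{Psi}. Likewise,
$$\|P\|_{L^2}^2=2\|Q\|_{L^2}^2+4a\la\rho,Q\ra+2\la R_1,R_2\ra+\Ot(t^{-4}).$$
When $\theta,\mu,b_k,\beta_k$ all vanish, $\la R_1,R_2\ra=h$. Its derivatives in these variables are $\Ot(t^{-2})$, and \eqref{massP} follows.

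\step3{Symmetries of the forces} We have
\begin{equation}\label{IW}
\lam_1^2T_1^{-1}I=2Q^2W+Q^2\overline W+2Q|W|^2+QW^2,
\end{equation}
where, with $\tilde y=e^\mu y+e^{\mu/2}z$,
$$W(y)=T_1^{-1}R_2(y)=e^\mu Q(\tilde y)\exp i\Big(-\theta+\beta_2\cdot\tilde y-\beta_1\cdot y-\tfrac14b_2|\tilde y|^2+\tfrac14b_1|y|^2\Big).$$
A similar formula holds for the second bubble. So $c_1$ and $c_2$ are smooth functions of $(z,\theta,\mu,b_1,b_2,\beta_1,\beta_2)$. By \eqref{overlap}, their derivatives of order at most two are $\Ot(t^{-2})$ as long as $|\mu|\le t^{-5/4}$. They have two symmetries.

(a) If $(\theta,\mu,\hat b,\hat\beta)=0$, then $(T_2^{-1}I)(y)=(T_1^{-1}I)(-y)$. Hence $c_1^j=c_2^j$ for $j=1,3,5,6$, and $c_1^j=-c_2^j$ for $j=2,4$.

(b) Changing the sign of $(\theta,b_1,b_2,\beta_1,\beta_2)$ conjugates $T_k^{-1}I$. In \eqref{defc}, the coefficients of the real components of $V$ depend only on $\re T_k^{-1}I$, and the other coefficients only on $\im T_k^{-1}I$. Thus $c_k^5$ is even and $c_k^6$ is odd under this change.

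By (b), the functions $c_k^6$, $\pa_\mu c_k^6$ and $\pa_\theta c_k^5$ are odd. They are therefore $\Ot(t^{-2}t^{-3/4})$. Now apply the mean value theorem along the segment on which $(\theta,\mu,\hat b,\hat\beta)$ goes to $0$, with $z$, $b$ and $\beta_1-\beta_2$ fixed. By (a) and \eqref{adm}, we obtain \eqref{cdiff}, and also
$$c_1^6-c_2^6=\theta\,\pa_\theta(c_1^6-c_2^6)\big|_0+\Ot(t^{-\frac72}),$$
where $|_0$ means evaluation at $\theta=\mu=b_k=0$, $\beta_k=0$.

It remains to compute this derivative. Testing \eqref{defc} against $iQ$ gives $c_k^6=-4\kappa\la\lam_k^2T_k^{-1}I,iQ\ra$. When $\mu,b_k,\beta_k$ vanish, $W=e^{-i\theta}Q_z$, and \eqref{IW} yields
$$c_1^6=-c_2^6=4\kappa\Big(G\sin\theta+\sin2\theta\int Q^2Q_z^2\Big).$$
Since $\int Q^2Q_z^2=\Ot(t^{-4})$, this proves \eqref{flux}.
\end{proof}

\subsection{Formal study of the modulation system}
This subsection only motivates the definitions \eqref{defY} and \eqref{defS}. Let $\pa_s=\lam^2\pa_t$, and suppose that $m_k=c_k$ and that the mass equals $2\|Q\|_{L^2}^2$. By \eqref{massP}, $a\approx-\kappa dG$. The mean parameters then satisfy
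$$b_s\approx-\kappa dG,\qquad d_s\approx db,\qquad\lam\approx2/d.$$
This system has the solution $b^2\approx2\kappa G$, $\zeta\approx t$, which is the regime of \cite{MR}. The differences satisfy
$$\theta_s\approx-2\mu,\qquad\mu_s\approx-\hat b,\qquad\hat b_s\approx\hat a,\qquad\hat a_s\approx8\kappa G\theta.$$
We therefore set
\begin{equation}\label{defY}
\omega=(16\kappa G)^{\frac14},\qquad Y=(Y_0,Y_1,Y_2,Y_3)=\Big(\theta,\ -\frac{2\mu}\omega,\ \frac{2\hat b}{\omega^2},\ \frac{2\hat a}{\omega^3}\Big).
\end{equation}
Then $\pa_sY_j\approx\omega Y_{j+1}$, with indices modulo $4$, and the eigenvalues are $\pm\omega$, $\pm i\omega$. The hyperbolic and oscillatory coordinates are
\begin{equation}\label{defS}
S_\pm=Y_0\pm Y_1+Y_2\pm Y_3,\qquad N=(N_1,N_2)=(Y_0-Y_2,\ Y_1-Y_3).
\end{equation}
Backwards in time, the unstable quantities are $\zeta/t-1$ and $S_-$.

\subsection{Decomposition of the solution}
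We write $v=P(p)+\e$ and impose the sixteen conditions
\begin{equation}\label{orth}
\la\e,\chi T_kV^j\ra=0\qquad\text{for }k=1,2\text{ and all }j.
\end{equation}

\begin{lemma}[Modulation]\label{l:mod}
Let $t$ be large. Suppose that $v^0=P(p^0)+\e^0$ satisfies \eqref{orth}, that $p^0$ is admissible at time $t$, and that $\|\e^0\|_{L^2}\le t^{-7/4}$. Then for $v$ close to $v^0$ in $L^2(B)$, there is a unique $p$ close to $p^0$ such that $\e=v-P(p)$ satisfies \eqref{orth}. The map $v\mapsto p$ is $C^1$ on this neighborhood in $L^2(B)$.
\end{lemma}

\begin{proof}
Use the variations $(\delta\lam_k/\lam_k,\delta\xi_k/\lam_k,\delta\gamma_k,\delta\beta_k,\delta b_k,\delta a_k)$ as coordinates. The corresponding derivatives of $P_k$ are $-iT_kV^l+\Ot(t^{-1})$ in $L^2$. By \eqref{overlap} and \eqref{tail}, the Jacobian matrix of \eqref{orth} is, up to sign and transposition, $\operatorname{diag}(\mathcal A,\mathcal A)+\Ot(t^{-1})$. The implicit function theorem applies.
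\end{proof}

\section{Backwards uniform estimates}\label{s3}

Let $T$ be large and $\sigma=(\sigma_1,\sigma_2)\in[-1,1]^2$. Define the final parameters $p(T)$ by
\begin{equation}\label{final}
\begin{gathered}
\zeta(d)=T\big(1+\tfrac12\sigma_1\big),\quad\xi_k=\xi_k^\infty,\quad\lam=2/d,\quad\beta_k=0,\quad\gamma_2=0,\\
b=(2\kappa G)^{\frac12},\quad a=-2\kappa h,\quad N=0,\quad S_+=0,\quad S_-=\sigma_2/T.
\end{gathered}
\end{equation}
By \eqref{zeta}, these relations determine $p(T)$, with $d$ large, as a continuous function of $\sigma$. Let $v$ be the solution of \eqref{eqv} with $v(T)=P(p(T))\in C_c^\infty(B)$. It is an $H^2$ solution. Lemma~\ref{l:mod} provides $C^1$ parameters $p(t)$ for $t$ near $T$, with $\e(T)=0$.

\begin{proposition}[Uniform estimates]\label{p:unif}
There exists $t_0$ with the following property. For every $T>t_0$, there is $\sigma\in[-1,1]^2$ such that $v$ and its decomposition exist on $[t_0,T]$. On this interval, $p(t)$ is admissible and
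$$\|\e(t)\|_{H^1}\le t^{-\frac74},\qquad|p'(t)|\lesssim\ell^2,$$
with a constant independent of $T$.
\end{proposition}

The proof takes up the rest of this section. All constants, and all $o(1)$ terms as $t\to\infty$, are uniform in $T$ and $\sigma$. The time $t_0$ is taken large.

\subsection{Bootstrap assumptions}
Set $Z_1=2(\zeta/t-1)$ and $Z_2=tS_-$. Consider the bounds
\begin{equation}\label{BS1}
\begin{gathered}
\|\e\|_{H^1}\le t^{-\frac74},\quad|\xi_k-\xi_k^\infty|\le\ell^{-1},\quad|\beta_k|\le t^{-1}\ell^{-\frac72},\quad|\hat\beta|\le t^{-\frac32},\\
|a|\le t^{-2},\quad\big|b-(2\kappa G)^{\frac12}\big|\le\tfrac12(2\kappa G)^{\frac12},\quad|N|\le t^{-\frac34},\quad|S_+|\le t^{-1},
\end{gathered}
\end{equation}
and
\begin{equation}\label{BS2}
|Z_1|\le1,\qquad|Z_2|\le1.
\end{equation}
At $t=T$, the bounds \eqref{BS1} are strict and $(Z_1,Z_2)=\sigma$. Let $t^*=t^*(\sigma)$ be the infimum of the times $t\in[t_0,T]$ such that the solution and its decomposition exist and satisfy \eqref{BS1}--\eqref{BS2} on $[t,T]$.

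On this interval $d$ stays large, by continuity and the bound on $Z_1$. We have $\omega\asymp t^{-1/2}\ell^{-3/2}$ and $|Y|\lesssim t^{-3/4}$, and one checks at once that $p(t)$ is admissible. The $H^1$ norm of $v$ is bounded there, and so is $p'$ by the proof of Lemma~\ref{l:m} below. By the local theory and Lemma~\ref{l:mod}, the solution and its decomposition extend to a neighborhood of $[t^*,T]$. We now work on $[t^*,T]$, where
\begin{equation}\label{eqe}
i\pa_t\e+\Delta\e+f(P+\e)-f(P)+\Psi=0\ \text{ in }D_t,\qquad\e|_{\pa D_t}=0.
\end{equation}

\subsection{Control of the parameters}

\begin{lemma}[Modulation equations]\label{l:m}
We have
\begin{equation}\label{mc}
|m_k-c_k|=\Ot(t^{-\frac72}),\qquad|m_k|\lesssim g,\qquad a=-\kappa dG+O(g).
\end{equation}
Consequently, $\Xi=\Psi-\chi\Phi$ satisfies $\|\Xi\|_{H^1}=\Ot(t^{-7/2})$, and
\begin{equation}\label{speeds}
\frac{|\lam_k'|+|\xi_k'|}{\lam_k}+|\gamma_k'-\lam^{-2}|+|\beta_k'|+|b_k'|+|a_k'|\lesssim\frac1{t\ell}.
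\end{equation}
\end{lemma}

\begin{proof}
\step1{Differentiation of the orthogonality conditions} Let $\eta=T_k^{-1}(\chi\e)$, so that $\la\eta,V^j\ra=0$. By \eqref{eqe}, on the whole plane,
$$(i\pa_t+\Delta)(\chi\e)=-\chi\big(f(P+\e)-f(P)\big)-\chi\Psi+2\nabla\chi\cdot\nabla\e+\e\Delta\chi.$$
We apply $\lam_k^2T_k^{-1}$, use \eqref{conj}, and take the scalar product with $iV^j$. The terms are estimated as follows.
\begin{itemize}
\item The time derivative gives $\la i\pa_t\eta,iV^j\ra=0$.
\item The terms containing derivatives of $\chi$ are $O(t^{-8})$, by \eqref{tail}.
\item The terms $\frac14a_k|y|^2\eta+m_k\cdot\mathrm M\eta$ contribute $O((t^{-2}+|m|)\|\e\|_{L^2})$.
\item Replacing $f(P+\e)-f(P)$ by $f'(R_k)\e$ costs $\Ot(t^{-2})\|\e\|_{H^1}+\Ot(1)\|\e\|_{H^1}^2$, by \eqref{overlap} and \eqref{tail}.
\item The linear terms then add up to $\la\mathcal L\eta,iV^j\ra=\la\eta,\mathcal L(iV^j)\ra=0$.
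\end{itemize}
Therefore
$$\la\lam_k^2T_k^{-1}(\chi\Psi),iV^j\ra=\Ot(t^{-\frac72})+O(t^{-\frac74})|m|.$$
By \eqref{Psi}, \eqref{defc}, \eqref{overlap} and \eqref{tail}, the left side equals
$$\la(m_k-c_k)\cdot V,iV^j\ra+\Ot(t^{-4})+\Ot(t^{-2})|m|.$$
Inverting $\mathcal A$, we first get $|m|=\Ot(t^{-2})$, and then $|m_k-c_k|=\Ot(t^{-7/2})$. In particular, $|m_k|\lesssim g$. The bound on $\Xi$ follows from \eqref{Psi}, and \eqref{speeds} follows from \eqref{defm}, \eqref{adm} and \eqref{sizes}.

\step2{Conservation of mass} By \eqref{orth}, $\la P,\e\ra=\sum_ka_k\la\chi T_k\rho,\e\ra=O(t^{-15/4})$. Hence $\|v\|_{L^2}^2=\|P\|_{L^2}^2+O(t^{-7/2})$. We compare the times $t$ and $T$, using \eqref{massP} and \eqref{final}. This gives $a=-2\kappa h+\Ot(t^{-11/4})$, and Lemma~\ref{l:int} completes the proof.
\end{proof}

\subsection{Energy functional}
We first define a multiplier $X$ which follows the motion of the boundary and vanishes near the bubbles. In case (F), take $X=0$.

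In case (E), near $0$ the domain $\Omega$ is $\{x_2>q(x_1)\}$, with $q(0)=q'(0)=0$. On any fixed bounded set and for $t$ large, $D_t$ is then $\{x_2>q_t(x_1)\}$, where $q_t(x_1)=tq(x_1/t)$. Fix a smooth, compactly supported, nonincreasing function $\varphi:[0,\infty)\to[0,1]$ with $\varphi=1$ on $[0,36]$ and $r|\varphi'(r)|\le\frac14$. This is possible because $\int^\infty dr/r=\infty$. Fix a smooth function $\psi$ with $\psi=1$ on $(-\infty,1]$ and $\psi=0$ on $[2,\infty)$. Set
$$X(t,x)=\frac1t\Big[x-\varphi(|x|)\Big(x+\psi(x_2)\big(x_1q_t'(x_1)-q_t(x_1)\big)\mathbf e_2\Big)\Big].$$
The field multiplied by $\varphi$ is tangent to the graph of $q_t$ on $\supp\varphi$. Hence, with $\nu$ the outer normal,
\begin{equation}\label{X1}
X=0\ \text{ on }B,\qquad X\cdot\nu=\frac{x\cdot\nu}t\ \text{ on }\pa D_t.
\end{equation}
On bounded sets, $x_1q_t'-q_t$ and its derivatives are $O(t^{-1})$. The Jacobian matrix of $(1-\varphi)x$ is symmetric, with eigenvalues $1-\varphi$ and $1-\varphi-r\varphi'$. Also $|x|\lesssim t$ on $D_t$. Thus on $D_t$, for all $w\in\mathbb C^2$,
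\begin{equation}\label{X2}
\begin{gathered}
|X|\lesssim1,\qquad|\pa_tX|+|\nabla X|+|\nabla^3X|\lesssim t^{-1},\\
\re\sum_{j,l}\pa_jX_l\,w_j\overline{w_l}\le\frac{\frac54+o(1)}t\,|w|^2.
\end{gathered}
\end{equation}

Let $\|\e\|_\lam^2=\|\nabla\e\|_{L^2}^2+\lam^{-2}\|\e\|_{L^2}^2$, and define
\begin{gather*}
\mathcal H=\|\e\|_\lam^2-2\int\Big(F(P+\e)-F(P)-\re\big(f(P)\bar\e\big)\Big)-2\la\chi\Phi,\e\ra,\\
\mathcal J=\im\int(X\cdot\nabla\e)\,\bar\e,\qquad\mathcal F=\mathcal H-\mathcal J.
\end{gather*}

\begin{proposition}[Coercivity and backwards growth]\label{p:en}
There is $c>0$ such that
\begin{equation}\label{Fest}
\mathcal F\ge c\|\e\|_\lam^2-\Ot(t^{-\frac{15}4}),\qquad\frac{d\mathcal F}{dt}\ge-\frac3t\mathcal F-\Ot(t^{-\frac{19}4}).
\end{equation}
\end{proposition}

\begin{proof}
\step1{Coercivity} Let $\mathcal Q(\e)=\|\e\|_\lam^2-\la f'(P)\e,\e\ra$. Choose fixed smooth functions with $\chi_0^2+\chi_1^2+\chi_2^2=1$, such that for $k=1,2$, $\chi_k=1$ on $\{|x-\xi_k^\infty|\le\frac12\}$ and $\chi_k=0$ outside $\{|x-\xi_k^\infty|\le\frac34\}$. Since $\|\e\|_{L^2}\le\lam\|\e\|_\lam$,
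$$\mathcal Q(\e)=\sum_{k=0}^2\mathcal Q(\chi_k\e)+O(\lam^2)\|\e\|_\lam^2.$$
On $\supp\chi_0$, $\lam|P|=o(1)$. On $\supp\chi_k$ with $k=1,2$, $\lam|P-R_k|=o(1)$, and the phase in $T_k$ has gradient $\Ot(t^{-1})$. So $\eta_k=T_k^{-1}(\chi_k\e)$ satisfies
$$\mathcal Q(\chi_k\e)=\lam^{-2}\la\mathcal L\eta_k,\eta_k\ra+o(1)\|\e\|_\lam^2.$$
By \eqref{orth}, $\la\eta_k,V^j\ra=o(1)\|\e\|_{L^2}$. We deduce from \eqref{coer} that
$$\mathcal Q(\e)\ge\|\chi_0\e\|_\lam^2+c\sum_{k=1}^2\|\chi_k\e\|_\lam^2-o(1)\|\e\|_\lam^2.$$
Since $\chi_0=1$ outside $B$, this gives the two estimates
\begin{equation}\label{Qest}
\|\e\|_\lam^2\lesssim\mathcal Q(\e),\qquad\int_{D_t\setminus B}|\nabla\e|^2\le(1+o(1))\mathcal Q(\e).
\end{equation}
The cubic and quartic terms of $\mathcal H$ are $\Ot(t^{-21/4})$. Moreover $\la\chi\Phi,\e\ra=\Ot(t^{-15/4})$ and $|\mathcal J|\lesssim\lam\|\e\|_\lam^2$. Therefore
\begin{equation}\label{FQ}
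\mathcal F=(1+o(1))\mathcal Q(\e)+\Ot(t^{-\frac{15}4}),
\end{equation}
which proves the first estimate in \eqref{Fest}.

\step2{Variation of $\mathcal H$} In case (E), the function $\tilde\e(t,x)=\e(t,tx)$ belongs to $C(H^2\cap H^1_0(\Omega))\cap C^1(L^2(\Omega))$, and it has the same Dirichlet integral as $\e$. Differentiating this integral and using Rellich's identity, we find
$$\frac d{dt}\|\nabla\e\|_{L^2}^2=-2\Big\la\pa_t\e+\frac xt\cdot\nabla\e,\Delta\e\Big\ra=-2\la\pa_t\e,\Delta\e\ra-\mathcal B,\qquad\mathcal B=\int_{\pa D_t}\frac{x\cdot\nu}t|\pa_\nu\e|^2.$$
In case (F), the first and last expressions agree if we set $\mathcal B=0$. The other integrands of $\mathcal H$ vanish on $\pa D_t$. Set
$$\mathrm D=\pa_t-i\lam^{-2},\qquad\mathcal K=-\Delta\e+\lam^{-2}\e-f(P+\e)+f(P)-\chi\Phi.$$
Equation \eqref{eqe} reads $\mathrm D\e=-i(\mathcal K-\Xi)$. The functional $\mathcal H$ is unchanged when $\e$, $P$ and $\Phi$ are multiplied by a common phase. So we may use $\mathrm D$ in place of $\pa_t$ when we differentiate it:
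$$\mathcal H'+\mathcal B=2\la\mathcal K,i\Xi\ra+(\lam^{-2})'\|\e\|_{L^2}^2-2\la f(P+\e)-f(P)-f'(P)\e,\mathrm DP\ra-2\la\chi\mathrm D\Phi,\e\ra.$$

The function $\Xi$ is compactly supported in $B$. After an integration by parts, Lemma~\ref{l:m} shows that the first term is $\Ot(t^{-7/4}t^{-7/2})$. By \eqref{speeds}, the second term is $O((t\ell)^{-1})\|\e\|_\lam^2$.

Next, $(\pa_{\gamma_1}+\pa_{\gamma_2})P=iP$, and the same identity holds for $\Phi$. By \eqref{speeds} and Lemma~\ref{l:app}(ii),
$$\|\mathrm DP\|_{L^\infty}\lesssim(\lam t\ell)^{-1},\qquad\|\mathrm D\Phi\|_{L^2}=\Ot(t^{-3}).$$
We also have $|f(P+\e)-f(P)-f'(P)\e|\lesssim\lam^{-1}|\e|^2+|\e|^3$. Altogether,
\begin{equation}\label{dH}
\mathcal H'=-\mathcal B+O\big((t\ell)^{-1}\big)\|\e\|_\lam^2+\Ot(t^{-\frac{19}4}).
\end{equation}

\step3{Variation of $\mathcal J$} On the support of $X$, $P$ and $\Psi$ vanish, so $\e$ solves the cubic equation there. Using $\e=0$ on $\pa D_t$ and integrating by parts,
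\begin{align*}
\mathcal J'&=\im\int(\pa_tX\cdot\nabla\e)\bar\e-\la\Delta\e+f(\e),\,2X\cdot\nabla\e+\e\dv X\ra\\
&=\im\int(\pa_tX\cdot\nabla\e)\bar\e+2\re\sum_{j,l}\int\pa_jX_l\,\pa_j\e\,\pa_l\bar\e-\frac12\int\Delta(\dv X)|\e|^2\\
&\qquad-\frac12\int(\dv X)|\e|^4-\int_{\pa D_t}(X\cdot\nu)|\pa_\nu\e|^2.
\end{align*}
By \eqref{X1}, the boundary integral equals $\mathcal B$. By \eqref{X2} and \eqref{Qest},
\begin{equation}\label{dJ}
\mathcal J'\le-\mathcal B+\frac{\frac52+o(1)}t\,\mathcal Q(\e).
\end{equation}

\step4{Conclusion} The boundary terms cancel when we subtract \eqref{dJ} from \eqref{dH}. Using \eqref{Qest}, we get
$$\mathcal F'\ge-\frac{11}{4t}\mathcal Q(\e)-\Ot(t^{-\frac{19}4}).$$
Since $\mathcal Q(\e)\ge0$, the second estimate in \eqref{Fest} follows from \eqref{FQ}.
\end{proof}

\subsection{End of the proof of Proposition~\ref{p:unif}}
We show that all the bounds \eqref{BS1} are strict on $[t^*,T]$. Then we choose $\sigma$. As before, $\pa_s=\lam^2\pa_t$. Note that $\lam_1^2=e^\mu\lam^2$ and $\lam_2^2=e^{-\mu}\lam^2$.

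\step1{The remainder} By \eqref{Fest}, $(t^3\mathcal F)'\ge-\Ot(t^{-7/4})$. Since $\mathcal F(T)=0$, integration on $[t,T]$ gives $\mathcal F\le\Ot(t^{-15/4})$. Hence $\|\e\|_{H^1}=\Ot(t^{-15/8})$, which improves the bound on $\e$.

\step2{Velocities, positions and mean parameters} By \eqref{defm} and \eqref{mc},
$$\Big(\frac{\beta_k}{\lam_k}\Big)'=\lam_k^{-3}\big(m_k^4-\tfrac12b_km_k^2\big)=O(t^{-2}\ell^{-3}).$$
Since $\beta_k(T)=0$, we get $|\beta_k|\lesssim t^{-1}\ell^{-4}$. Summing over $k$ and using \eqref{cdiff}, we also get $(\beta_1/\lam_1+\beta_2/\lam_2)'=\Ot(t^{-11/4})$. Thus $\hat\beta=\Ot(t^{-7/4})$. Next, $\xi_k'=\lam_k^{-1}(2\beta_k+m_k^2)=O(t^{-1}\ell^{-3})$, so $|\xi_k-\xi_k^\infty|\lesssim\ell^{-2}$. By \eqref{mc}, $|a|\lesssim t^{-2}\ell^{-5}$.

From \eqref{defm},
\begin{equation}\label{eqb}
\lam_k^2b_k'=a_k-b_k^2+2b_km_k^1+m_k^5.
\end{equation}
With \eqref{mc} and $|b_k|+|\beta_k|\lesssim g^{1/2}$, we obtain
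$$b_s=-\kappa dG+O(g),\qquad\frac{\lam_s}\lam=-b+\Ot(t^{-2}),\qquad d_s=db+O(g^{\frac12}).$$
By Lemma~\ref{l:int}, $G_s=-dbG+O(g^{3/2})$. The leading terms cancel in
$$(b^2-2\kappa G)'=O(\lam^{-2}g^{\frac32})=O(t^{-3}\ell^{-7}).$$
Integrating from $T$, we find $|b^2-2\kappa G|\lesssim g/\ell$. Since $b>0$, this means $b=(2\kappa G)^{1/2}(1+O(\ell^{-1}))$. The bounds on $\beta_k$, $\hat\beta$, $\xi_k$, $a$ and $b$ in \eqref{BS1} are now all improved.

Using \eqref{zeta} and \eqref{sizes}, we also obtain
\begin{equation}\label{dzeta}
d'=\frac2\zeta\big(1+O(\ell^{-1})\big),\qquad\frac{d\zeta}{dt}=1+O(\ell^{-1}),\qquad\frac{\omega'}\omega=-\frac1{2\zeta}+O\Big(\frac1{t\ell}\Big).
\end{equation}

\step3{Differences of the parameters} By \eqref{defm}, $\lam_k^2\gamma_k'=1+\Ot(t^{-2})$ and $\lam_k\lam_k'=-b_k+m_k^1$. We multiply these equations, \eqref{eqb} and $\lam_k^2a_k'=m_k^6$ by $\lam^2/\lam_k^2=e^{\mp\mu}$, and take the difference between $k=1$ and $k=2$. By \eqref{mc}, \eqref{cdiff} and \eqref{flux},
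\begin{align*}
\theta_s&=-2\mu+\Ot(t^{-2}),&\mu_s&=-\hat b+O(g^{\frac12}|\mu|)+\Ot(t^{-\frac{11}4}),\\
\hat b_s&=\hat a+O(g^{\frac12}|\hat b|)+\Ot(t^{-3}),&\hat a_s&=8\kappa G\theta+\Ot(t^{-\frac72}).
\end{align*}
In the last equation, we used $\mu\,m_k^6=\Ot(t^{-4})$. Let $\varpi=\omega/\lam^2\asymp t^{-1/2}\ell^{1/2}$. Recall that $\omega^{-1}=\Ot(t^{1/2})$, $g^{1/2}\lam^{-2}\asymp(t\ell)^{-1}$ and $|Y|\lesssim t^{-3/4}$. With \eqref{dzeta}, the system becomes
\begin{equation}\label{sysY}
Y_j'=\varpi Y_{j+1}+\frac j{2\zeta}Y_j+O\big(t^{-\frac74}\ell^{-1}\big),\qquad j=0,1,2,3,\quad Y_4=Y_0.
\end{equation}

Since $|S_\pm|\le t^{-1}$, we have $Y_2=-\frac12N_1+O(t^{-1})$, $Y_1=\frac12N_2+O(t^{-1})$ and $Y_3=-\frac12N_2+O(t^{-1})$. Therefore
$$N_1'=\varpi N_2+\frac{N_1}{2\zeta}+O\big(t^{-\frac74}\ell^{-1}\big),\qquad N_2'=-\varpi N_1+\frac{N_2}\zeta+O\big(t^{-\frac74}\ell^{-1}\big).$$The terms in $\varpi$ cancel in $(|N|^2)'$, and the terms in $1/\zeta$ have a favorable sign. Hence $(|N|^2)'\ge-Ct^{-5/2}\ell^{-1}$. As $N(T)=0$, we get $|N|^2\lesssim t^{-3/2}\ell^{-1}$, which improves the bound on $N$.

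From \eqref{sysY} we also get
\begin{equation}\label{sysS}
(tS_\pm)'=\pm\varpi\,tS_\pm+O(t^{-\frac34}),\qquad\text{where }\varpi\gg t^{-\frac34}.
\end{equation}
So $|tS_+|$ has positive derivative whenever it equals $\frac12$. Since it vanishes at $T$, it stays below $\frac12$ on $[t^*,T]$. All the bounds \eqref{BS1} are now strict.

\step4{Choice of the final data} By \eqref{dzeta} and \eqref{sysS},
$$Z_1'=-\frac{Z_1}t+O\Big(\frac1{t\ell}\Big),\qquad Z_2'=-\varpi Z_2+O(t^{-\frac34}).$$
Thus, for $j=1,2$ and $t\in[t^*,T]$,
\begin{equation}\label{trans}
|Z_j(t)|=1\quad\Longrightarrow\quad(Z_j^2)'(t)<0.
\end{equation}
Suppose that $t^*(\sigma)>t_0$ for every $\sigma\in[-1,1]^2$. Since \eqref{BS1} is strict, $(Z_1,Z_2)(t^*)$ lies on the boundary of the square $[-1,1]^2$. By \eqref{trans}, the curve $(Z_1,Z_2)$ is in the open square for $t\in(t^*,T)$, and outside the closed square for $t$ slightly less than $t^*$. The solution and its parameters depend continuously on $\sigma$, so $t^*$ is a continuous function of $\sigma$. If $\sigma$ is on the boundary of the square, then $t^*=T$ by \eqref{trans}.

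Hence $\sigma\mapsto(Z_1,Z_2)(t^*(\sigma))$ is a continuous retraction of the square onto its boundary. This contradicts Brouwer's theorem, so $t^*(\sigma)=t_0$ for some $\sigma$. The bound on $p'$ follows from \eqref{speeds}. Proposition~\ref{p:unif} is proved.\qed

\section{Compactness arguments}\label{s4}

\subsection{Passage to the limit}
Let $v_n=P(p_n)+\e_n$ be given by Proposition~\ref{p:unif} with $T=n$. Let $u_n$ be the corresponding solution of \eqref{nls}, which is $v_n$ itself in case (F) and is given by \eqref{pc} in case (E).

On any compact subinterval of $[t_0,\infty)$ in case (F), or of $[-1/t_0,0)$ in case (E), the sequence $u_n$ is bounded in $H^1_0(\Omega)$ for $n$ large. By the equation, $\pa_tu_n$ is bounded in $H^{-1}(\Omega)$. By the Rellich and Ascoli theorems, a subsequence converges to some $u$, locally uniformly in time in $L^p(\Omega)$ for every $p<\infty$, and weakly in $H^1_0$ at each time. The limit is a weak solution of \eqref{nls}, locally bounded in $H^1_0$. By uniqueness, it is the continuous $H^1_0$ solution.

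We subtract from both phases $\gamma_{k,n}$ the same multiple of $2\pi$, so that they are bounded at $t_0$. The functions $p_n$ are locally uniformly Lipschitz. Along a further subsequence they converge to a path $p(t)$, which is admissible for all $t\ge t_0$. By weak lower semicontinuity, the solution $v$ of \eqref{eqv} corresponding to $u$ satisfies
\begin{equation}\label{lim}
v(t)=P(p(t))+\e(t),\qquad\|\e(t)\|_{H^1}\le t^{-\frac74}\qquad\text{for all }t\ge t_0.
\end{equation}
By \eqref{adm}, \eqref{sizes} and \eqref{tail},
\begin{equation}\label{lim2}
\Big\|P(p(t))-e^{i\gamma_1}\sum_{k=1}^2\frac1\lam Q\Big(\frac{\cdot-\xi_k}\lam\Big)\Big\|_{H^1(\R^2)}=\Ot(t^{-\frac34}),\qquad\lam=\frac{1+o(1)}{\log t},\qquad\xi_k\to\xi_k^\infty.
\end{equation}

\subsection{Proof of Theorem~\ref{th1}}
After a rigid motion, $x_0=0$, $\mathbf n=\mathbf e_2$ and $\mathbf e=\mathbf e_1$. We use case (E), and take $t_1=1/t_0$. For $\tau=-1/t$, formula \eqref{pc} can be written as
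$$u(\tau,x)=t\,w(t,tx),\qquad w(t,x)=e^{-i|x|^2/(4t)}v(t,x).$$
Since $|x|\lesssim t$ on $D_t$, multiplication by $e^{-i|x|^2/(4t)}$ is bounded on $H^1(D_t)$, uniformly in $t$. On $B$, which contains the support of $P$, this factor is $1+O(t^{-1})$ in $C^1$. By \eqref{lim},
$$\|w(t)-P(p(t))\|_{H^1(D_t)}=\Ot(t^{-1}).$$
With \eqref{lim2}, this gives \eqref{dec1} at time $\tau$, with scale $|\tau|\lam(t)$, centers $|\tau|\xi_k(t)$ and phase $\gamma_1(t)$. The remainder satisfies $\|r\|_{L^2}+|\tau|\,\|\nabla r\|_{L^2}=\Ot(t^{-3/4})$.

Both centers tend to $0$. The distance between them, and their distances to $\pa\Omega$, tend to infinity in units of the scale. This proves \eqref{rate}. Finally, $P$ vanishes for $|x|\ge35$. So the $H^1$ norm of $u(\tau)$ on $\Omega\cap\{|x|>35|\tau|\}$ is at most $Ct\|\e(t)\|_{H^1}\le Ct^{-3/4}$.\qed

\subsection{Proof of Theorem~\ref{th2}}
After a rotation, $\mathbf e=\mathbf e_1$. The domain $\Omega'=x_*+r_0^{-1}(\Omega-x_0)$ contains $\overline B$. Let $v$ be the solution obtained above in case (F) for $\Omega'$, and set
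$$u(t,x)=\frac1{r_0}\,v\Big(t_0+\frac t{r_0^2},\ x_*+\frac{x-x_0}{r_0}\Big).$$
Then $u\in C([0,\infty),H^1_0(\Omega))$ solves \eqref{nls}, and the conclusion follows from \eqref{lim} and \eqref{lim2}.\qed

\end{document}
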